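# A jointly Gaussian Hungarian construction for marginal and multivariate empirical processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kosorok and Ma approximate the $p$ marginal empirical processes of a sample by $p$ Brownian bridges. Each bridge is Gaussian, but the family need not be. We construct jointly Gaussian bridges with exactly the cross-covariances of the data. The error is $O(\sqrt{\Delta/n}\,\log n\,\log(np))$, where $\Delta\le p$ measures dependence, and the factor $\sqrt{\Delta/n}$ is optimal. We also obtain the Komlós–Major–Tusnády rate $n^{-1/2}$, up to logarithms, for the empirical distribution function of an arbitrary law on $\mathbb R^d$. Both results follow from a dimension-free exponential coupling inequality for sums of random vectors.

## 1. Setting and earlier results

Let $X_i=(X_{i1},\dots,X_{ip})$, $1\le i\le n$, be i.i.d. vectors in $\mathbb R^p$, with $n\ge2$. Let $F_j$ be the distribution function of coordinate $j$. For $J\subset\{1,\dots,p\}$ and $t\in\mathbb R^J$ put
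$$\alpha_J(t)=n^{-1/2}\sum_{i=1}^n\big(1\{X_{iJ}\le t\}-P(X_{1J}\le t)\big),\qquad \alpha_j=\alpha_{\{j\}}.$$
We write $|\cdot|$ for the Euclidean norm and $\preceq$ for the positive semidefinite order. The letters $C,c$ denote positive universal constants, and $C_d$ depends only on $d$. The probability space may be enlarged by independent uniform variables.

**Marginal processes.** Kosorok and Ma [10, Theorem 2] apply the theorem of Komlós, Major and Tusnády [9] to each coordinate. They obtain Brownian bridges $B_j$, conditionally independent given the data, such that
$$\Big\|\max_{j\le p}\|\alpha_j-B_j\circ F_j\|_\infty\Big\|_{\psi_1}\le \frac{C\log(np)}{\sqrt n}.\tag{1}$$
This does not identify the joint law of the bridges. It therefore gives no Gaussian approximation for a statistic that involves several coordinates.

**Joint approximation in fixed dimension.** Jointly Gaussian bridges can be read off from an approximation of the multivariate process $\alpha_J$. For $|J|=d\ge2$, the best published rates I know are the following.

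- For an arbitrary law, Borisov [2] obtained $n^{-1/(4d-2)}$, and Dedecker, Merlevède and Rio [4] obtained $n^{-1/6}$, both up to logarithms.
- For the uniform law on the cube, Massart [11] and Rio [14] obtained $n^{-1/(2d)}$ up to logarithms. Tusnády [16] obtained $n^{-1/2}\log^2n$ when $d=2$.
- Beck [1] proved the lower bound $n^{-1/2}(\log n)^{(d-1)/2}$.

See Cattaneo, Masini and Underwood [3] for a recent survey.

**Sums in growing dimension.** For normalized sums of vectors with $p$ bounded coordinates, Yurinskii's coupling has sup-norm error $(p^2/n)^{1/6}$, up to logarithms [3]. Zhai [17] and Eldan, Mikulincer and Zhai [6] proved nearly optimal bounds on the Euclidean mean square error. Ruan [15] recently bounded the mean square error in every direction of an eigenbasis of the covariance, under a single coupling. Applied directly, these results give a vanishing sup-norm error only when $p\ll\sqrt n$.

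## 2. New results

**Definition.** A family of random elements $(\xi^1,\dots,\xi^p)$ has *dependence level at most* $\Delta\ge1$ if its law has one of the following representations, with measurable maps $g_j$.

- **(Loc)** $\xi^j=g_j(\zeta_l:l\in N_j)$ for finitely many independent random elements $\zeta_l$, called sources. Each $N_j$ has at most $a$ elements, each $l$ belongs to at most $k$ of the sets $N_j$, and $1\le ak\le\Delta$.
- **(Gau)** $\xi^j=g_j(Y_j,\eta_j)$, where $Y,\eta_1,\dots,\eta_p$ are independent, $Y\sim N(0,R)$, and $\lambda_{\max}(R)/\lambda_{\min}(R)\le\Delta$.

Every family has level at most $p$, since one may use a single source. Independent blocks of size $k$ have level at most $k$. The simulation models of [10] have level at most $40$ for every $p$. Applying a measurable map to each $\xi^j$ does not increase the level.

**Theorem 1.** *Suppose the coordinates of $X_1$ have dependence level at most $\Delta$. There are jointly Gaussian standard Brownian bridges $B_1,\dots,B_p$ such that*
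$$\operatorname{Cov}\big(B_j(F_j(s)),B_{j'}(F_{j'}(t))\big)=\operatorname{Cov}\big(\alpha_j(s),\alpha_{j'}(t)\big)\tag{2}$$
*for all $j,j',s,t$, and such that for all $x\ge0$,*
$$P\Big(\max_{j\le p}\|\alpha_j-B_j\circ F_j\|_\infty>C\sqrt{\Delta/n}\;\log n\;(\log(np)+x)\Big)\le e^{-x}.$$

In particular, the $\psi_1$ norm in (1) is at most $C\sqrt{\Delta/n}\,\log n\,\log(np)$. For bounded $\Delta$, this tends to zero when $\log p=o(\sqrt n/\log n)$. With no assumption on the dependence, it tends to zero when $p=o(n/\log^4n)$.

The next theorem has exactly the hypotheses of (1): both $p$ and the dependence are arbitrary.

**Theorem 2.** *Let the law of $X_1$ be arbitrary.*

*(a) Partition the coordinates into groups of size at most $k$. There are standard Brownian bridges $B_j$ that are jointly Gaussian and satisfy (2) within each group, and for which the bound of Theorem 1 holds with $\Delta=k$.*

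*(b) Let $d\le p$. There are centered Gaussian processes $G_J$, one for each $J$ with $|J|=d$, such that $G_J$ has the covariance of $\alpha_J$ and, for all $x\ge0$,*
$$P\Big(\max_{|J|=d}\|\alpha_J-G_J\|_\infty>C_d\,\frac{(\log n)^d(\log(np)+x)}{\sqrt n}\Big)\le e^{-x}.$$

*The processes attached to different groups, or to different sets $J$, are conditionally independent given the data. The conditional law of each depends only on its own columns of the data.*

Taking $p=d$ in (b) gives the rate
$$n^{-1/2}(\log n)^{d+1}$$
for every law on $\mathbb R^d$. This improves the exponent $1/6$ to $1/2$, which is optimal by Beck's bound. For $d\ge3$ it improves the known exponent even for the uniform law.

**Theorem 3.** *For $1\le\Delta\le p$ there is a law with pairwise independent coordinates and dependence level at most $\Delta$ that has the following property. If $(G_j)_{j\le p}$ is centered and jointly Gaussian with the covariance of $(\alpha_j)_{j\le p}$, then under every coupling*
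$$P\Big(\max_{j\le p}\|\alpha_j-G_j\|_\infty\ge\tfrac1{64}\sqrt{\min(\Delta,n)/n}\Big)\ge\tfrac12.$$

Thus Theorem 1 is optimal up to its logarithmic factors when $\Delta\le n$. Under arbitrary dependence, the threshold for a jointly Gaussian version of (1) is $p\approx n$, up to logarithms.

The upper bounds all come from the following inequality. It is already new for $p=\Delta=1$, that is, for an arbitrary random vector in the unit ball.

**Theorem 4.** *Let $\xi=(\xi^1,\dots,\xi^p)\in\mathbb R^D$ consist of $p$ vector blocks with $|\xi^j|\le1$ and dependence level at most $\Delta$. Let $S$ be the sum of $n$ independent copies of $\xi-E\xi$. There is a coupling of $S$ with $Z\sim N(0,\operatorname{Cov}S)$ such that*
$$E\,e^{\langle u,S-Z\rangle}\le \exp(C\Delta|u|^2\log n)\qquad\text{whenever }|u|\le c/\sqrt\Delta.\tag{3}$$
*Consequently, for all $u\in\mathbb R^D$ and $x\ge0$,*
$$P\big(|\langle u,S-Z\rangle|>C\sqrt\Delta\,|u|\,(\log n+x)\big)\le e^{-x}.\tag{4}$$

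The constants do not depend on $D$ or on the covariance, and one coupling serves all $u$ and $x$. For example, suppose $|X_{ij}|\le1$. Then (4) and a union bound couple the $p$ normalized sample means to a Gaussian vector with sup-norm error $O(\sqrt{\Delta/n}\,\log(np))$. For arbitrary dependence, this vanishes when $p=o(n/\log^2n)$.

I do not claim that the logarithmic factors are optimal. For $k=1$ or $d=1$, Theorem 2 has one more factor $\log n$ than (1). The same loss occurs relative to Tusnády's bound for the uniform law on the square.

**Method.** Following [6], we embed each summand in a continuous martingale and compare the quadratic variation of the sum with its mean. We match the two through resolvents instead of matrix square roots. These resolvents are the Gaussian case of Eldan's stochastic localization [5], which is also used in [15]. The main new steps are a dimension-free exponential estimate for this matching (Lemma 5), its summation over time (Proposition 6), and embeddings adapted to the dependence (Section 5). The dyadic factorization in Section 6 is standard in discrepancy theory; see [12]. The lower bound adapts Zhai's lattice argument [17].

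## 3. A distance between covariance matrices

For a matrix $A\succeq0$ and $t>0$, let
$$K_A(t)=A(A+tI)^{-1}=I-t(A+tI)^{-1}.$$
Diagonalizing $A$ shows that
$$0\preceq K_A(t)\preceq I,\qquad \int_0^\infty K_A(t)^2\,dt=A.\tag{5}$$
Fix a unit vector $u$ and define
$$\rho(A,B)^2=\int_0^\infty|(K_A(t)-K_B(t))u|^2\,dt.$$
Then $\rho$ satisfies the triangle inequality. By (5) and a change of variable,
$$\rho(A,B)^2\le2u^\top Au+2u^\top Bu,\qquad \rho(\beta A,\beta B)^2=\beta\rho(A,B)^2\quad(\beta>0).\tag{6}$$
The resolvent identity gives
$$K_A(t)-K_B(t)=t(A+tI)^{-1}(A-B)(B+tI)^{-1}.$$
The matrix $t(A+tI)^{-1}$ is a contraction, and so is $K_A(t)-K_B(t)$ by (5). Hence
$$|(K_A(t)-K_B(t))u|\le\min\big\{1,\ |(A-B)(B+tI)^{-1}u|\big\}.\tag{7}$$

We use the Rosenthal inequality of Pinelis [13, Theorem 4.1] in the following form. If $y_i$ are independent centered vectors in a Hilbert space with $|y_i|\le h$, then for $r\ge2$,
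$$\Big(E\Big|\sum_iy_i\Big|^r\Big)^{1/r}\le C\Big(\sqrt r\,\Big(\sum_iE|y_i|^2\Big)^{1/2}+rh\Big).\tag{8}$$

**Lemma 5.** *There is a universal $c_0>0$ with the following property. If $A=\sum_{i=1}^nA_i$, where the $A_i$ are independent and $0\preceq A_i\preceq\beta I$, then*
$$E\exp\big(c_0\,\rho(A,EA)^2/\beta\big)\le2.$$

*Proof.* By (6) we may take $\beta=1$. Put $B=EA$ and $v_t=(B+tI)^{-1}u$. Then $|v_t|\le1/t$. Diagonalizing $B$ gives
$$\int_0^\infty v_t^\top Bv_t\,dt\le1.$$
The vectors $y_i=(A_i-EA_i)v_t$ satisfy $|y_i|\le1/t$. Since $A_i^2\preceq A_i$, they also satisfy $\sum_iE|y_i|^2\le v_t^\top Bv_t$. For an integer $q\ge1$, inequality (8) with $r=2q$ gives
$$\big\|\,|(A-B)v_t|^2\big\|_{L^q}\le C\big(q\,v_t^\top Bv_t+q^2t^{-2}\big).$$
Use the first bound in (7) for $t\le q$ and the second for $t>q$. By Minkowski's inequality,
$$\|\rho(A,B)^2\|_{L^q}\le q+C\int_q^\infty\big(q\,v_t^\top Bv_t+q^2t^{-2}\big)\,dt\le C'q.$$
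Expanding the exponential and using $q^q\le e^qq!$ proves the lemma. ∎

## 4. From martingale embeddings to couplings

Let $W$ be a finite-dimensional Brownian motion with augmented natural filtration $(\mathcal F_s)$. A *$b$-embedding* of a centered random vector is a martingale $M_s=\int_0^s\Gamma\,dW$ with two properties. First, $M_\infty$ has the law of that vector. Second, $A(s)=\Gamma(s)\Gamma(s)^\top$ satisfies
$$E[A(s)\mid\mathcal F_r]\preceq b^2e^{-(s-r)}I\qquad(0\le r\le s).\tag{9}$$
Taking $r=0$ shows that $M$ is bounded in $L^2$.

If (9) holds instead with $\kappa e^{-(s-r)/\tau}I$ on the right, then $s\mapsto M_{\tau s}$ is a $\sqrt{\kappa\tau}$-embedding.

**Proposition 6.** *Let $S$ be a sum of $n\ge2$ independent centered vectors in $\mathbb R^D$, each having a $b$-embedding. Then $S$ can be coupled with $Z\sim N(0,\operatorname{Cov}S)$ so that (3) holds with $\Delta$ replaced by $b^2$.*

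*Proof.* By scaling, take $b=1$. Realize the embeddings with independent Brownian motions. Let $A_i(s)$ be their rate matrices and $(\mathcal F_s)$ their joint filtration. Put $\mathcal F_r=\mathcal F_0$ for $r<0$.

The sum of the embeddings is a martingale $M=\int\Gamma\,dW$ with
$$\Gamma(s)\Gamma(s)^\top=A(s):=\sum_iA_i(s).$$
Its limit $M_\infty$ has the law of $S$. Put $\bar A(s)=EA(s)$, so that $\int_0^\infty\bar A(s)\,ds=\operatorname{Cov}S$.

**Step 1: the coupling.** Define
$$H(s)=\int_0^\infty K_{A(s)}(t)K_{\bar A(s)}(t)\,dt.$$
By (5),
$$\begin{pmatrix}A&H\\H^\top&\bar A\end{pmatrix}=\int_0^\infty\begin{pmatrix}K_A\\K_{\bar A}\end{pmatrix}\begin{pmatrix}K_A\\K_{\bar A}\end{pmatrix}^{\!\top}dt\succeq0.$$
Therefore $AA^+H=H$ and $\bar A-H^\top A^+H\succeq0$, where $A^+$ is the pseudoinverse. With a further independent Brownian motion $W'$, set
$$Z_s=\int_0^sH^\top A^+\Gamma\,dW+\int_0^s(\bar A-H^\top A^+H)^{1/2}\,dW'.$$
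The quadratic variation of this martingale has the deterministic density $\bar A(s)$. Hence $Z=Z_\infty$ has law $N(0,\operatorname{Cov}S)$. The cross variation of $M$ and $Z$ has density $AA^+H=H$.

This construction does not involve $u$. Now fix a unit vector $u$. The martingale $\langle u,M_s-Z_s\rangle$ has quadratic variation density
$$Q(s)=u^\top(A-H-H^\top+\bar A)u=\rho(A(s),\bar A(s))^2.$$
We bound $V=\int_0^\infty Q(s)\,ds$ by splitting the integral at $T=\lceil\log n\rceil$.

**Step 2: times up to $T$.** For integers $m\ge0$ put
$$A^{(m)}(s)=E[A(s)\mid\mathcal F_{s-m}],\qquad h_m(s)=\rho\big(A^{(m)}(s),A^{(m+1)}(s)\big)^2.$$
We have $A^{(0)}(s)=A(s)$. If $m\ge s$, then $A^{(m)}(s)=\bar A(s)$ and $h_m(s)=0$.

Suppose $m<s$. The matrix $E[A_i(s)\mid\mathcal F_{s-m}]$ depends only on the $i$th Brownian motion. By (9), it lies between $0$ and $e^{-m}I$. Given $\mathcal F_{s-m-1}$, these $n$ matrices are independent, and their sum has conditional mean $A^{(m+1)}(s)$. Lemma 5, applied conditionally, gives
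$$E\big[\exp(c_0e^mh_m(s))\mid\mathcal F_{s-m-1}\big]\le2.$$
This also holds trivially when $m\ge s$.

The variable $h_m(s)$ is $\mathcal F_{s-m}$-measurable. Successive conditioning therefore gives, for every $m$ and every $\sigma\in[0,1)$,
$$E\exp\Big(c_0e^m\sum_{\ell=0}^{T-1}h_m(\sigma+\ell)\Big)\le2^T.\tag{10}$$

Let $\gamma=1-e^{-1/2}$ and $w_m=\gamma e^{-m/2}$, so that $\sum_mw_m=1$. By the triangle inequality for $\rho$ and Cauchy–Schwarz,
$$Q(s)\le\Big(\sum_m\sqrt{h_m(s)}\Big)^2\le\sum_m\frac{h_m(s)}{w_m}=\gamma^{-2}\sum_mw_me^mh_m(s).$$
Apply Jensen's inequality first to the weights $w_m$ and then to the integral over $\sigma\in[0,1)$. From (10) we obtain
$$E\exp\Big(c_0\gamma^2\int_0^TQ(s)\,ds\Big)\le2^T.\tag{11}$$

**Step 3: times after $T$.** Let $\Theta_i=\int_T^\infty u^\top A_i(s)u\,ds$. For an integer $q\ge1$, successive conditioning with (9) gives
$$E\Theta_i^q\le q!\int_{T<s_1<\dots<s_q}e^{-s_1}e^{-(s_2-s_1)}\cdots e^{-(s_q-s_{q-1})}\,ds_1\cdots ds_q=q!\,e^{-T}\le\frac{q!}n.$$
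Thus $E\Theta_i\le1/n$ and $Ee^{\Theta_i/2}\le1+1/n$. By independence, $\Theta=\sum_i\Theta_i$ satisfies $E\Theta\le1$ and $Ee^{\Theta/2}\le e$. By (6), $\int_T^\infty Q\le2\Theta+2E\Theta$. Hence
$$E\exp\Big(\tfrac14\int_T^\infty Q(s)\,ds\Big)\le e^{3/2}.\tag{12}$$

**Step 4: conclusion.** By (11), (12) and Cauchy–Schwarz, $Ee^{c_1V}\le n^C$ for a universal $c_1>0$.

Put $N=\langle u,M_\infty-Z\rangle$. The exponential supermartingale gives $Ee^{2\theta N-2\theta^2V}\le1$ for every real $\theta$. If $2\theta^2\le c_1$, then Cauchy–Schwarz and Jensen's inequality yield
$$Ee^{\theta N}\le\big(Ee^{2\theta^2V}\big)^{1/2}\le\big(Ee^{c_1V}\big)^{\theta^2/c_1}\le\exp(C'\theta^2\log n).$$
Since the unit vector $u$ was arbitrary, the proposition follows. ∎

## 5. Construction of the embeddings

**Lemma 7.** *In Theorem 4, suppose (Loc) holds and each source takes finitely many values. Then $\xi-E\xi$ has a $C\sqrt{ak}$-embedding.*

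*Proof.* Let $\mu_l$ range over the simplex of probability vectors on the values of $\zeta_l$, and write $\mu=(\mu_l)_l$. Define
$$f_j(\mu)=\sum_{z=(z_l)_{l\in N_j}}g_j(z)\prod_{l\in N_j}\mu_l(z_l),\qquad f=(f_1,\dots,f_p).$$
The polynomial $f$ is affine in each $\mu_l$, and $|f_j|\le1$ on the product of the simplices.

For each face of positive dimension of each simplex, fix a unit vector parallel to that face. Let $e_l$ be this vector for the face whose relative interior contains $\mu_l$. Set $e_l=0$ when $\mu_l$ is a vertex. Let $v_l(\mu)$ be the derivative of $f$ with respect to $\mu_l$ in the direction $e_l$.

Start each $\mu_l$ at the law of $\zeta_l$. With independent scalar Brownian motions $W_l$, solve
$$d\mu_l=\frac{e_l}{\sqrt{1+|v_l(\mu)|^2}}\,dW_l.$$
Until some $\mu_l$ reaches the boundary of its current face, the coefficients are smooth and bounded, so there is a unique strong solution. At that time, restart with the new faces. Each restart lowers the dimension of a face, so there are only finitely many restarts. The process is therefore defined for all times.

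Since $f$ is affine in each $\mu_l$ and the $W_l$ are independent, Itô's formula has no drift term:
$$df(\mu)=\sum_l\gamma_l\,dW_l,\qquad \gamma_l=\frac{v_l}{\sqrt{1+|v_l|^2}}.$$
Let $T_l$ be the time at which $\mu_l$ reaches a vertex. Then $|\gamma_l(s)|\le1\{s<T_l\}$. Moreover, $\gamma_l$ is supported on the blocks $j$ with $l\in N_j$.

Consider the martingale $\big(\mu_l,(f_j(\mu))_{j:\,l\in N_j}\big)$. Its squared norm is at most $1+k\le2k$. Before time $T_l$, its $dW_l$-coefficient has norm exactly $1$. The Itô isometry gives
$$E[(T_l-r)_+\mid\mathcal F_r]\le2k.$$
Put $\tau=2ek$. By Markov's inequality, $P(T_l>r+\tau\mid\mathcal F_r)\le e^{-1}1\{T_l>r\}$. Iterating,
$$P(T_l>s\mid\mathcal F_r)\le e^{1-(s-r)/\tau}\qquad(r\le s).$$

For $u=(u^1,\dots,u^p)$, the rate matrix $A=\sum_l\gamma_l\gamma_l^\top$ satisfies
$$u^\top A(s)u\le\sum_l1\{T_l>s\}\sum_{j:\,l\in N_j}|u^j|^2.$$
Each $j$ occurs at most $a$ times in this double sum. Hence
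$$E[A(s)\mid\mathcal F_r]\preceq a\,e^{1-(s-r)/(2ek)}I.\tag{13}$$

Finally, for each list of values $(z_l)$, the product $\prod_l\mu_l(z_l)$ is a bounded martingale. It converges to the indicator that the terminal vertices are $(z_l)$. So the terminal vertices have the joint law of the sources, and $f(\mu(\infty))$ has the law of $\xi$. The martingale $f(\mu(s))-E\xi$, with time rescaled, is the required embedding. ∎

**Lemma 8.** *In Theorem 4, suppose (Gau) holds and each $g_j$ takes finitely many values in the unit ball. Then $\xi-E\xi$ has a $C\sqrt\Delta$-embedding.*

*Proof.* Rescale $Y$, absorbing the scale into the $g_j$, so that $I\preceq R\preceq\Delta I$. In law, $Y=Y'(1)+\varepsilon$, where $Y'(s)=(R-I)^{1/2}W_s$ and $\varepsilon$ is an independent standard Gaussian vector.

With $N$ a standard normal variable independent of $\eta_j$, put
$$f_{j,v}(y)=E\,g_j(y+\sqrt v\,N,\eta_j).$$
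For $v\ge1$, this function is smooth and
$$|f_{j,v}'(y)|=v^{-1/2}\big|E[N\,g_j(y+\sqrt v\,N,\eta_j)]\big|\le1.$$

On $0\le s\le1$, use the martingale $E[\xi\mid W_r,\ r\le s]-E\xi$. Its $j$th block is
$$f_{j,v_j(s)}(Y_j'(s))-E\xi^j,\qquad v_j(s)=1+(1-s)(R_{jj}-1)\ge1.$$
Its differential is $\Lambda(s)(R-I)^{1/2}dW$, where column $j$ of $\Lambda(s)$ is $f'_{j,v_j(s)}(Y'_j(s))$ placed in block $j$. These columns are orthogonal and have norm at most $1$. Thus $A(s)\preceq\Delta I$ for $s<1$.

Given $(W_r)_{r\le1}$, the blocks of $\xi$ are independent and finitely valued. From time $1$ onward, run the process of Lemma 7 with $a=k=1$, starting from these conditional laws and using new Brownian motions. The combined martingale is continuous, and its limit has the law of $\xi-E\xi$.

For $1\le r\le s$, the bound (13) holds with $a=k=1$. For $r<1\le s$, condition first on $\mathcal F_1$ and apply (13). For $s<1$, use $A(s)\preceq\Delta I$. In all three cases,
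$$E[A(s)\mid\mathcal F_r]\preceq e^2\Delta\,e^{-(s-r)/(2e)}I.$$
Rescaling time completes the proof. ∎

**Proof of Theorem 4.** Under the finiteness assumptions of Lemma 7 or Lemma 8, inequality (3) follows from Proposition 6. In general, we approximate $\xi$ in $L^2$ by vectors $\xi^{(m)}$ that satisfy those assumptions.

Under (Gau), round each $g_j$ to a finite net of the unit ball. Under (Loc), $\xi$ is measurable with respect to a product of countably generated $\sigma$-fields of the sources. Take its conditional expectations along increasing finite partitions that generate these $\sigma$-fields. They converge to $\xi$ in $L^2$. By independence, block $j$ still depends only on the sources in $N_j$, and it still has norm at most $1$.

Let $(S^{(m)},Z^{(m)})$ be the resulting couplings. Their marginals converge weakly to the laws of $S$ and $Z$. The couplings are therefore tight, and any subsequential limit is a coupling of $S$ and $Z$. For each $u$, the function $(s,z)\mapsto e^{\langle u,s-z\rangle}$ is continuous and nonnegative, so (3) passes to the limit.

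For $u\ne0$, inequality (4) follows from Markov's inequality and (3) applied to $\pm cu/(\sqrt\Delta\,|u|)$. ∎

## 6. Proofs of Theorems 1 and 2

We use the transfer theorem [7, Theorem 6.10]. It says that if $(S,Z)$ is a random pair in Polish spaces and $S'$ has the law of $S$, then some measurable function $Z'$ of $S'$ and an independent uniform variable makes $(S',Z')$ equal in law to $(S,Z)$. This lets us realize the coupling of Theorem 4 on the space of the data. It also lets us extend a Gaussian vector of grid values to a continuous Gaussian process.

### Reduction to uniform marginals

With independent uniform variables $V_{ij}$, put
$$U_{ij}=F_j(X_{ij}-)+V_{ij}\big(F_j(X_{ij})-F_j(X_{ij}-)\big).$$
This is the usual randomized probability transform. Each $U_{ij}$ is uniform on $(0,1)$, and $X_{ij}=F_j^{-1}(U_{ij})$ almost surely. Thus, almost surely, $X_{ij}\le t$ if and only if $U_{ij}\le F_j(t)$, for all $t$.

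The dependence level at most doubles. Under (Loc), each coordinate gains one private source. Under (Gau), the new variable is absorbed into $\eta_j$.

Let $\beta_J$ be the empirical process of the vectors $U_{iJ}$, indexed by $[0,1]^J$. Then
$$\alpha_J(t)=\beta_J\big((F_j(t_j))_{j\in J}\big).$$
Let $B_J$ denote a centered Gaussian process with the covariance of $\beta_J$. Since the marginals are uniform,
$$E(B_J(s)-B_J(t))^2\le\sum_{j\in J}|s_j-t_j|.\tag{14}$$
So $B_J$ has a continuous version, which we use. When $J=\{j\}$, it is a standard Brownian bridge.

### Discretization

Choose $L$ with $n\le2^L<2n$. Let $\pi t$ be the result of rounding each coordinate of $t$ down to a multiple of $2^{-L}$.

**Lemma 9.** *If $|J|=d$ and $x\ge0$, then under any coupling, with probability at least $1-e^{-x}$,*
$$\sup_t|\beta_J(t)-\beta_J(\pi t)|+\sup_t|B_J(t)-B_J(\pi t)|\le C_d\,\frac{\log n+x}{\sqrt n}.$$

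*Proof.* The set $\{y\le t\}\setminus\{y\le\pi t\}$ lies in a union of at most $d$ slabs of the form $\{y:r2^{-L}<y_j\le(r+1)2^{-L}\}$. There are $d2^L$ such slabs, each of probability $2^{-L}\le1/n$.

Let $N^*$ be the largest number of observations in a slab. The first supremum is at most $d(N^*+1)/\sqrt n$. Each slab count $N$ is binomial with mean at most $1$, so $Ee^N\le e^{e-1}$. Hence
$$P(N^*>y)\le2dn\,e^{e-1-y}.$$

Now fix a grid cell with lower corner $t_0$. By (14) and Dudley's entropy bound, the expected supremum of $|B_J(t)-B_J(t_0)|$ over the cell is at most $C_d/\sqrt n$. Each of these increments has variance at most $d/n$. By Gaussian concentration, the supremum exceeds its mean by more than $\sqrt{2dy/n}$ with probability at most $e^{-y}$. See [8] for both Gaussian inequalities.

There are at most $(2n)^d$ cells. Take a union bound and choose $y=C_d\log n+x$. ∎

### Factorization of indicators

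Let $\mathcal D$ be the family of dyadic intervals $(r2^{-\ell},(r+1)2^{-\ell}]\subset(0,1]$ with $0\le\ell\le L$. For $y\in(0,1]$ put
$$\phi(y)=(L+1)^{-1/2}\big(1_I(y)\big)_{I\in\mathcal D},$$
so that $|\phi(y)|=1$. If $t$ is a grid point, then $(0,t]$ is a disjoint union of at most $L+1$ members of $\mathcal D$. Let $\psi_t$ be $(L+1)^{1/2}$ times the indicator vector of these members. Then
$$1\{y\le t\}=\langle\psi_t,\phi(y)\rangle,\qquad|\psi_t|\le L+1\le C\log n.\tag{15}$$

### Proof of Theorem 1

Apply Theorem 4 to the i.i.d. vectors $(\phi(U_{i1}),\dots,\phi(U_{ip}))$, whose blocks have dependence level at most $2\Delta$. Write $S^j$ and $Z^j$ for the blocks of $S$ and $Z$. By (15), at every grid point,
$$\beta_j(t)=n^{-1/2}\langle\psi_t,S^j\rangle.$$
The centered Gaussian vector $(n^{-1/2}\langle\psi_t,Z^j\rangle)_{j,t}$ has the same covariance as these grid values. By transfer, extend it to a continuous jointly Gaussian process $(B_1,\dots,B_p)$ with the covariance of $(\beta_1,\dots,\beta_p)$. These are standard Brownian bridges, and they satisfy (2).

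There are at most $2np$ pairs $(j,t)$ with $t$ on the grid. By (4), (15) and a union bound, with probability at least $1-e^{-x}/2$,
$$\max_j\max_{t\text{ on the grid}}|\beta_j(t)-B_j(t)|\le C\sqrt{\Delta/n}\;\log n\;(\log(np)+x).$$
Apply Lemma 9 to each $j$, with $x+\log(2p)$ in place of $x$. Adding the two bounds proves the theorem, since $\alpha_j=\beta_j\circ F_j$. ∎

### Proof of Theorem 2

(a) Each group has dependence level at most $k$. Apply Theorem 1 to each group, using only its own columns and its own independent auxiliary variables. Replace $x$ by $x+\log p$ and take a union bound over the groups.

(b) Fix $J$ with $|J|=d$. Apply Theorem 4, with one block and $\Delta=1$, to the unit vectors $\bigotimes_{j\in J}\phi(U_{ij})$. For a grid point $t$, (15) gives
$$1\{U_{iJ}\le t\}=\Big\langle\bigotimes_{j\in J}\psi_{t_j},\ \bigotimes_{j\in J}\phi(U_{ij})\Big\rangle,\qquad\Big|\bigotimes_{j\in J}\psi_{t_j}\Big|\le(L+1)^d.$$
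Extend the Gaussian grid values to a process $B_J$ as before. Apply (4) at the at most $(2n)^d$ grid points, and then apply Lemma 9. This gives
$$P\Big(\|\beta_J-B_J\|_\infty>C_d\,\frac{(\log n)^d(\log n+x)}{\sqrt n}\Big)\le e^{-x}.$$
Put $G_J(t)=B_J((F_j(t_j))_{j\in J})$.

Carry out this construction for every $J$ with separate independent auxiliary variables, including separate copies of the $V_{ij}$. Replace $x$ by $x+d\log p$ and take a union bound over the at most $p^d$ sets $J$.

In both parts, each constructed process is a function of its own data columns and its own auxiliary variables. This proves the statements about conditional laws. ∎

## 7. Proof of Theorem 3

Let $k$ be the largest power of $2$ not exceeding $\min(\Delta,n)$. Let $H$ be a $k\times k$ Hadamard matrix, so that its entries are $\pm1$ and $HH^\top=H^\top H=kI$.

Let the first $k$ coordinates of $X_1$ be a uniformly chosen column of $H$, multiplied by an independent fair sign. Let the remaining coordinates be independent fair signs. Then (Loc) holds with $a=1$ and this $k$. The coordinates are uncorrelated fair signs, so they are pairwise independent.

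Restrict attention to the first $k$ coordinates and to $t=0$. The sum of the observations equals $HN$ for a random vector $N\in\mathbb Z^k$. Since $1\{X_{ij}\le0\}=(1-X_{ij})/2$,
$$\alpha(0):=(\alpha_j(0))_{j\le k}=-\frac{HN}{2\sqrt n}.$$
The vector $G(0)=(G_j(0))_{j\le k}$ is centered Gaussian with covariance $I/4$. Hence $g=-2\sqrt n\,H^{-1}G(0)$ is centered Gaussian with covariance $(n/k)I$. Under every coupling,
$$\max_{j\le k}|\alpha_j(0)-G_j(0)|\ge\frac{|H(N-g)|}{2\sqrt{nk}}=\frac{|N-g|}{2\sqrt n}\ge\frac1{2\sqrt n}\Big(\sum_{l=1}^k\operatorname{dist}(g_l,\mathbb Z)^2\Big)^{1/2}.\tag{16}$$

Each $g_l$ has variance at least $1$, so its density is unimodal and bounded by $(2\pi)^{-1/2}$. Its density modulo $1$ is therefore at most $1+2(2\pi)^{-1/2}<2$. It follows that
$$P\big(\operatorname{dist}(g_l,\mathbb Z)\le\tfrac1{16}\big)\le\tfrac14.$$
By Markov's inequality, with probability at least $1/2$, at least $k/2$ of these distances exceed $1/16$. On that event, the sum in (16) is at least $k/512\ge\min(\Delta,n)/1024$. The right side of (16) is then at least $\frac1{64}\sqrt{\min(\Delta,n)/n}$. ∎
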